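\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bF}{\overline{\mathbb{F}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\End}{{\rm End}}
\newcommand{\tw}{\{\!\{\tau\}\!\}}
\newcommand{\lra}{\longrightarrow}

\title[Hecke orbits in special characteristic]
{The Hecke orbit conjecture for Drinfeld modular varieties and moduli of $\cD$-shtukas}
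\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the function field analogue of the Hecke orbit conjecture of Chai and Oort for the special fibres of three families of varieties, in every rank and characteristic. They are the Drinfeld modular varieties, the modular varieties of $\cD$-elliptic sheaves, and the proper moduli spaces of $\cD$-shtukas with simple zeros and poles at distinct places. The closure of an orbit under the Hecke correspondences at a single place is a union of connected components of a closed Newton stratum. In the proper cases we use Hasse invariants to reach a supersingular point, and then determine all prime ideals of its deformation ring which are stable under an open subgroup of the stabilizer group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $E$ be an elliptic curve over $\bF_p$ and let $\ell\neq p$ be a prime. The curves joined to $E$ by isogenies of $\ell$-power degree form a finite set if $E$ is supersingular, and a Zariski dense subset of the $j$-line otherwise. Chai \cite{C1} extended the density statement to ordinary points of Siegel modular varieties. The Hecke orbit conjecture of Chai and Oort (see \cite{O2}) predicts that every prime-to-$p$ Hecke orbit is dense in its central leaf, that is, in the locus on which the $p$-divisible group is geometrically constant. D'Addezio and van Hoften \cite{DH} proved it for Shimura varieties of Hodge type, under a hypothesis on the size of $p$.

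The same problem arises over function fields. In generic characteristic, the density of Hecke orbits on Drinfeld modular varieties enters the work of Breuer \cite{Br} and Hubschmid \cite{Hu} on the Andr\'e--Oort conjecture. The Newton strata of the special fibres were studied by Boyer \cite{Bo} and by Hartl and Yu \cite{HY}. We know of no earlier determination of the closures of Hecke orbits in special fibres of dimension greater than one.

Let $F$ be a global function field, $\infty$ a place of $F$, and $k$ an algebraic closure of the constant field. Let $M$ be one of the following varieties over $k$, of rank $r$ and level $I$ (Section \ref{sec:var} has the precise definitions):
\begin{itemize}
\item[(a)] the fibre of a Drinfeld modular variety at a good place $o$;
\item[(b)] the fibre at a good place $o$ of the modular variety of $\cD$-elliptic sheaves attached to a division algebra;
\item[(c)] a proper moduli space of $\cD$-shtukas with simple zeros and poles at pairwise distinct good places $o$.
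\end{itemize}
We write $\Sigma$ for the set of these places $o$. A point of $M$ has a height $h=(h_o)_{o\in\Sigma}$ with $1\le h_o\le r$. The loci of constant height are at once the Newton strata and the central leaves. Let $M^{\ge h}$ be the closed locus where the height is at least $h_o$ at each $o$. Our main result is the following.

\begin{thm}\label{main}
Let $v$ be a place outside $\Sigma\cup I\cup\{\infty\}$ at which the underlying algebra splits.
\begin{enumerate}
\item Let $Z\subset M$ be a closed subset which is stable under the Hecke correspondences at $v$. Then every irreducible component of $Z$ is a connected component of $M^{\ge h}$ for some $h$.
\item If $x\in M(k)$ has height $h$, the Zariski closure of its $v$-Hecke orbit is a union of connected components of $M^{\ge h}$.
\item In cases {\rm (a)} and {\rm (b)}, the prime-to-$o$ Hecke orbit of $x$ is Zariski dense in $M^{\ge h}$.
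\end{enumerate}
\end{thm}

Case (a) is the easier one. There we let Hecke translates degenerate to Drinfeld modules of rank $r-1$ and argue by induction. In cases (b) and (c) there is no boundary. We show with Hasse invariants that $Z$ contains a supersingular point, and the question becomes local at that point.

To state the local result, let $k[[u_1,\dots,u_{n-1}]]$ be the equicharacteristic deformation ring of the formal $\F_q[[\pi]]$-module of dimension one and height $n\ge2$ over $k$. The group $\cO_\DD^\times$ acts on it, where $\DD$ is the division algebra of invariant $1/n$ over $\F_q((\pi))$. Let $C$ be the completed algebraic closure of $k((t))$, with valuation ring $\cO_C$ and maximal ideal $\m$.

\begin{thm}\label{local}
Let $K$ be an open subgroup of the group of elements of reduced norm one in $\DD$. Let $1\le h<n$, and let $a\in\m^{n-1}$ satisfy $a_1=\dots=a_{h-1}=0$ and $a_h\ne0$. Then no non-zero element of $\cO_C[[u_h,\dots,u_{n-1}]]$ vanishes on the orbit $Ka$. In particular, the only $K$-stable prime ideals of $k[[u_1,\dots,u_{n-1}]]$ are the ideals $(u_1,\dots,u_{h-1})$ with $1\le h\le n$.
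\end{thm}

Chai \cite{C2} raised the corresponding question for formal groups over $\Z_p$, and we make no claim about that case. For the proof of Theorem \ref{local} we compute how an element close to $1+\pi^Nd$ moves the point $a$. In Serre--Tate coordinates the displacement is, to arbitrarily high order, the $q^{hN}$-th power of a vector $y(d)$ which is additive in $d$. An equation for the orbit therefore produces an additive equation for the vectors $y(d)$, and a rank computation shows that none exists.

Our method needs the local modules to have dimension one. Shtukas with more general modifications, and other reductive groups, are not treated here.

Section 2 collects the facts we use about $M$ and describes the finite Hecke orbits. Section 3, which does not depend on Section 2, proves Theorem \ref{local}. In Section 4 we apply Hasse invariants and treat the boundary of Drinfeld modular varieties. Theorem \ref{main} is proved in Section 5. The appendix contains a lemma on Frobenius powers which is used twice in Section 3.

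Several ideas come from earlier work. The passage from Hecke correspondences to a local stabilizer group, and the use of degenerations, are due to Chai \cite{C1}. Separating variables by high powers of Frobenius is the idea behind his rigidity theorem \cite{C3}. Forcing a complete curve to leave a stratum by means of a Hasse invariant is Raynaud's argument, as used by Oort \cite{O1}. Our coordinates imitate those of Katz \cite{Ka}, and the Laurent series in Section \ref{sec:indep} are modelled on Anderson's generating functions and on the period rings of Fargues and Fontaine \cite{FF}.

\section{Modular varieties of rank $r$}\label{sec:var}
In this section we fix the notation and state the standard results on which the global argument rests.

\subsection{The three families}
Let $X$ be a smooth, projective, geometrically connected curve over $\F_q$ with function field $F$ and adele ring $\A$, and put $k=\bF_q$. Let $D$ be a central simple $F$-algebra of dimension $r^2$ with a sheaf of maximal orders $\cD$. Let $\Sigma$ be a finite set of places different from $\infty$ at which $D$ splits, and choose a $k$-point of $X$ above each of them. Let $I\subset X$ be a non-empty finite subscheme disjoint from $\Sigma\cup\{\infty\}$. For a sheaf $\E$ on $X\times S$ we put ${}^\tau\E=({\rm id}\times{\rm Frob}_q)^*\E$.

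(a) Here $D=M_r(F)$ and $\Sigma=\{o\}$. Put $A=\Gamma(X\setminus\{\infty\},\cO_X)$. Then $M$ classifies Drinfeld $A$-modules of rank $r$ and characteristic $o$ with a level $I$ structure. It is smooth and affine \cite{Dr}.

(b) Here $D$ is a division algebra split at $\infty$, the place $\infty$ has degree one, and $\Sigma=\{o\}$. A $\cD$-elliptic sheaf over $S$ is a sequence of locally free right $\cD\boxtimes\cO_S$-modules $\E_i$ of rank one, with compatible injections $\E_i\to\E_{i+1}\leftarrow{}^\tau\E_i$ and with $\E_{i+r}=\E_i(\infty)$. The two cokernels are vector bundles of rank $r$ on $S$, supported at $\infty$ and at the chosen point above $o$ respectively. Then $M$ classifies these objects with a level $I$ structure, up to a shift of the index. It is smooth and projective \cite[\S\S4--6]{LRS}.

(c) Here $D$ is a division algebra and $\Sigma=\Sigma^+\sqcup\Sigma^-$ with $|\Sigma^+|=|\Sigma^-|$. We consider injections $\E\to\E'\leftarrow{}^\tau\E$ of locally free right $\cD\boxtimes\cO_S$-modules of rank one. The two cokernels are supported at the chosen points above $\Sigma^-$ and $\Sigma^+$ respectively, and at each point they are vector bundles of rank $r$ on $S$. Then $M$ classifies these diagrams with a level $I$ structure, up to twisting by powers of $\cO_X(\infty)$. We assume that $M$ is a proper scheme. This holds when $D$ is sufficiently ramified and $I$ is large (\cite{Laf}, \cite{Lau}).

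\subsection{Heights}
For $o\in\Sigma$, completion at $o$ and Morita equivalence give a divisible $\cO_o$-module $\G_o$ over $M$ of dimension one and height $r$. For $o\in\Sigma^-$ we first pass to the dual shtuka. We refer to \cite{Dr}, \cite{Bo} and \cite{HS} for the construction. Let $\omega_o$ be the line bundle of invariant differentials of $\G_o$. In cases (b) and (c) the cokernel at $o$ is a sum of $r$ copies of $\omega_o^{\pm1}$.

The height $h_o$ of $x\in M(k)$ is the height of the connected part of $\G_{o,x}$. The algebra $\End^0(\G_{o,x})$ has dimension $h_o^2+(r-h_o)^2$ over $F_o$. We call $x$ supersingular if $h_o=r$ for all $o$.

By the Serre--Tate theorem (\cite[\S5]{Dr}, \cite{Bo}, \cite{AH}), the ring $\widehat\cO_{M,x}$ is the completed tensor product of the deformation rings over $k$ of the modules $\G_{o,x}$. Drinfeld's description of these rings \cite[\S4]{Dr} shows that $M^{\ge h}$ is smooth of pure dimension $\sum_o(r-h_o)$. At a supersingular point we have
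\begin{equation}\label{ST}
\widehat\cO_{M,x}=k[[u_{o,i}\ :\ o\in\Sigma,\ 1\le i<r]],
\end{equation}
and $M^{\ge h}$ is defined by the $u_{o,i}$ with $i<h_o$.

\subsection{Hecke correspondences}
Let $v$ be as in Theorem \ref{main}. The level structures at $v$ define a pro-\'etale $\GL_r(\cO_v)$-torsor $M_v\to M$. The action extends to an action of $\GL_r(F_v)$ on $M_v$, which lifts to each $\G_o$. The $v$-Hecke orbit of $x\in M(k)$ is the image in $M$ of the orbit of a lift $\widetilde x\in M_v(k)$. A union of such orbits will be called \emph{stable}.

Let $\Delta_x$ be the $F$-algebra of endomorphisms up to isogeny of the object attached to $x$. Up to replacing algebras by their opposites, there are injections
\begin{equation}\label{inj}
\Delta_x\otimes_FF_v\hookrightarrow M_r(F_v),\qquad
\Delta_x\otimes_FF_o\hookrightarrow\End^0(\G_{o,x}).
\end{equation}
The stabilizer $\Gamma_x\subset\GL_r(F_v)$ of $\widetilde x$ consists of the elements of $\Delta_x^\times$ which preserve the object and its level structure away from $v$, up to the shift or twist allowed at $\infty$. In particular it contains $\Delta_x^\times\cap U$ for a compact open subgroup $U$ of $(\Delta_x\otimes\A^v)^\times$. See \cite{Ge}, \cite[\S\S9--10]{LRS} and \cite[Chapter III]{Laf}.

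In cases (a) and (b) the group $(D\otimes\A^{\infty,o})^\times$ acts on the tower of all levels prime to $o$ and $\infty$, and this defines the prime-to-$o$ Hecke orbits. The supersingular points form a single such orbit (\cite{Ge}, \cite{LRS}, \cite{Bo}).

\begin{lem}\label{comp}
The closure of a stable set is stable. Let $Z_0$ be an irreducible component of a closed stable set $Z$. Then the union of the orbits which meet $Z_0$ is a union of irreducible components of $Z$, all with the same dimension and generic height as $Z_0$.
\end{lem}
\begin{proof}
A Hecke correspondence at $v$ is a pair of finite \'etale maps $p_1,p_2:M'\to M$ under which heights correspond. A set $Z$ is stable if and only if $p_1^{-1}Z=p_2^{-1}Z$ for every such pair. Pull-back by $p_i$ commutes with closure, which gives the first claim. The components of $p_1^{-1}Z_0$ are components of $p_1^{-1}Z=p_2^{-1}Z$ of dimension $\dim Z_0$, and $p_2$ maps them onto components of $Z$.
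\end{proof}

\begin{prop}\label{finite}
Assume that $r\ge2$ and that the $v$-Hecke orbit of $x$ is finite. Then $x$ is supersingular. Moreover, the ideal in $\widehat\cO_{M,x}$ of any closed stable set is preserved by a group $\prod_{o}K_o$, where $K_o$ is open in the norm one group of $\End^0(\G_{o,x})$.
\end{prop}
\begin{proof}
The group $\Gamma_x$ is discrete in $\GL_r(F_v)$ because $\GL_r(\cO_v)$ acts freely on $M_v$. It is cocompact because the orbit $\Gamma_x\backslash\GL_r(F_v)/\GL_r(\cO_v)$ is finite. A proper parabolic subgroup is not unimodular, so it contains no cocompact lattice. Hence $\Gamma_x$ acts irreducibly on $F_v^r$.

A matrix commuting with $\Gamma_x$ has a bounded conjugacy class. Conjugating by diagonal matrices, we see that it is diagonal in every basis, and so it is a scalar. By the density theorem $\Gamma_x$ spans $M_r(F_v)$. Thus $\Delta_x$ is central simple of dimension $r^2$. Now \eqref{inj} gives $r^2\le h_o^2+(r-h_o)^2$. It follows that $h_o=r$ and $\Delta_x\otimes F_o=\End^0(\G_{o,x})$.

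The group $\Gamma_x$ fixes $\widetilde x$ and preserves the inverse image in $M_v$ of a stable set. Since $M_v\to M$ is pro-\'etale, $\Gamma_x$ acts on $\widehat\cO_{M,x}$ and preserves the ideal of that set. The action lifts to the modules $\G_o$, so it is the natural action through $\prod_o{\rm Aut}(\G_{o,x})$. The group ${\rm SL}_1(\Delta_x)$ is not compact at $v$. By strong approximation \cite{Pr}, its $F$-points are dense in its $\A^v$-points. Hence the closure of the image of $\Gamma_x$ contains a group $\prod_oK_o$ as in the statement. The action is continuous and ideals are closed, so this group also preserves the ideal.
\end{proof}

\section{Orbits in the Lubin--Tate space}
In this section we prove Theorem \ref{local}. Here $q$ is the cardinality of the residue field of the local field, and $p$ is its characteristic.

\subsection{Notation}
We write $R\tw$ for the ring of power series in $\tau$ with $\tau c=c^q\tau$, and we let $\tau$ act by $z\mapsto z^q$. The formal module of height $n$ over $k$ is the additive formal group with $\pi$ acting by $\tau^n$. Its endomorphism ring is $\cO_\DD=\F_{q^n}\tw$. In this way $\DD$ acts on $\m$, and $\pi z=z^{q^n}$. On the universal deformation, $\pi$ acts by
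$$\Phi_u=u_1\tau+\dots+u_{n-1}\tau^{n-1}+\tau^n$$
(see \cite[\S4]{Dr}). The absolute value of a vector is the maximum of those of its entries. By the definition of the action, for $g\in\cO_\DD^\times$ and $a\in\m^{n-1}$ there is $\theta_g\in\cO_C\tw$ such that
\begin{equation}\label{action}
\theta_g\Phi_a=\Phi_{ga}\theta_g,\qquad |\theta_g(z)-gz|\le|a|\quad(z\in\m).
\end{equation}
Also $ga\to a$ as $g\to1$.

From now on we fix $K$, $h$ and $a$ as in Theorem \ref{local}, and we put
$$m=n-h,\qquad\kappa=\F_{q^h},\qquad S=\{b\in\m^{n-1}\ :\ b_1=\dots=b_{h-1}=0\}\simeq\m^m .$$
The set $S$ contains $Ka$, because the height is an isomorphism invariant. We have
\begin{equation}\label{contract}
|\Phi_b(w)|\le|w|^{q^h}\qquad(b\in S,\ w\in\cO_C).
\end{equation}
We shall often use Moore's criterion: if $x_1,\dots,x_s\in C$ are linearly independent over $\F_q$, then $\det(x_i^{q^j})_{1\le i\le s,\,0\le j<s}\ne0$.

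\subsection{Two additive functions}
Let $\cB$ be the set of series $L=\sum_{j\in\Z}c_j\tau^j$ with $c_j\in\cO_C$ and $|c_{-j}|^{1/j}\to0$ as $j\to+\infty$. Such a series defines an $\F_q$-linear map $L:\m\to\m$. The set $\cB$ is stable under left multiplication by $\cO_C\tw$, and this multiplication corresponds to composition of maps.

\begin{lem}\label{iota}
For $b\in S$ the limit $\iota_b=\lim_{j}\Phi_b^j\tau^{-nj}$ exists and belongs to $\cB$. For $z\in\m$ the following hold.
\begin{enumerate}
\item $\iota_b(\pi z)=\Phi_b(\iota_b(z))$.
\item $|\iota_b(z)-\iota_{b'}(z)|\le|b-b'|$ for $b'\in S$. In particular $|\iota_b(z)-z|\le|b|$.
\item $\iota_{ga}(gz)=\theta_g(\iota_a(z))$ for $g\in\cO_\DD^\times$.
\item Let $(w_j)_{j\ge0}$ be a sequence in $\m$ with $\Phi_a(w_{j+1})=w_j$. Then there is $z\in\m$ with $|z-w_0|\le|a|$ and $\iota_a(\pi^{-j}z)=w_j$ for all $j$.
\end{enumerate}
\end{lem}
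\begin{proof}
The difference of two consecutive terms is $\Phi_b^j(\Phi_b-\tau^n)\tau^{-n(j+1)}$. Its coefficients have absolute value at most $|b|^{q^{hj}}$, and it involves only the $\tau^i$ with $i>-n(j+1)$. So the limit exists and lies in $\cB$.

Claim (1) is clear. Claim (2) holds because the coefficients of $\Phi_b^j-\Phi_{b'}^j$ are bounded by $|b-b'|$, and $\iota_0=1$. By \eqref{action} and \eqref{contract} we have
$$|\theta_g\Phi_a^j(\pi^{-j}z)-\Phi_{ga}^j(\pi^{-j}gz)|\le|a|^{q^{hj}},$$
which gives (3). In (4) we have $|\pi w_{j+1}-w_j|\le|a|$. Hence $z=\lim\pi^jw_j$ exists and $|\pi^{-j}z-w_j|\le|a|$ for all $j$. By \eqref{contract}, $\iota_a(\pi^{-j}z)=\lim_i\Phi_a^i(w_{i+j})=w_j$.
\end{proof}

\begin{lem}\label{alpha}
There is $\alpha=\sum_{i\ge0}\alpha_i\tau^i\in\cO_C\tw$ with $\alpha_0\neq0$ and $\alpha\Phi_a=\tau^h\alpha$. The element $\ell=\alpha\iota_a$ of $\cB$ is not identically zero on $\m$, and
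\begin{equation}\label{ell}
\ell(\pi z)=\ell(z)^{q^h}.
\end{equation}
\end{lem}
\begin{proof}
Put $a_n=1$ and $\alpha_i=0$ for $i<0$. The condition on $\alpha$ reads
$$\alpha_i^{q^h}-a_h^{q^i}\alpha_i=\sum_{j=h+1}^n\alpha_{i+h-j}\,a_j^{q^{i+h-j}}\qquad(i\ge0).$$
These equations are monic in $\alpha_i$, so they can be solved successively in $\cO_C$. Since $a_h\ne0$, we can take $\alpha_0\neq0$. The map $\Phi_a:\m\to\m$ is surjective, and hence so is $\iota_a$ by Lemma \ref{iota}-(4). As $\alpha$ is injective near $0$, we get $\ell\ne0$. Lemma \ref{iota}-(1) gives \eqref{ell}.
\end{proof}

The roots of $\Phi_a$ form an $\F_q$-subspace of $\m$ of dimension $m$. Choose a basis $w_{1,1},\dots,w_{m,1}$. Put $w_{i,j}=0$ for $j\le0$, and choose $w_{i,j}\in\m$ for $j\ge2$ with $\Phi_a(w_{i,j+1})=w_{i,j}$. By Lemma \ref{iota} there are $z_1,\dots,z_m\in\m$ such that
\begin{equation}\label{zi}
\iota_a(\pi^{-j}z_i)=w_{i,j}\quad(j\in\Z),\qquad |\ell(dz_i)|\le|\iota_a(dz_i)|\le|a|\quad(d\in\cO_\DD).
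\end{equation}
Let $\DD^0$ be the space of elements of $\DD$ of reduced trace zero. We define
$$y(d)=(\ell(dz_1),\dots,\ell(dz_m))\in\m^m,\qquad\Y=\{y(d)\ :\ d\in\DD^0\cap\cO_\DD\}.$$
The set $\Y$ is an $\F_q$-vector space. By \eqref{ell} it is stable under $y\mapsto y^{q^h}$, where powers of a vector are taken entry by entry.

\subsection{Independence}\label{sec:indep}
We first exclude linear relations among the coordinates on $\Y$, and then all relations.

\begin{prop}\label{linear}
Let $L_1,\dots,L_m\in\cB$. If $\sum_iL_i(dz_i)=0$ for all $d\in\DD^0$, then $L_i=0$ for all $i$.
\end{prop}
\begin{proof}
Let $\mathcal R$ be the ring of Laurent series in $T$ over $C$ which converge for $0<|T|<1$. It is an integral domain. For $L=\sum c_j\tau^j\in\cB$, $z\in\m$ and $s\in\Z$, consider the elements
$$L_{[s]}=\sum_{e\in\Z}c_{s+ne}T^e,\qquad z^{[s]}=\sum_{e\in\Z}z^{q^{s-ne}}T^e$$
of $\mathcal R$. Note that $z^{[s+n]}=Tz^{[s]}$. Comparing coefficients, we find for $\zeta\in\F_{q^n}$ and $0\le j<n$ that
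\begin{equation}\label{gen}
\sum_{e\in\Z}L(\zeta\tau^j\pi^{-e}z)\,T^e=\sum_{s=0}^{n-1}\zeta^{q^s}L_{[s]}\,z^{[s+j]}.
\end{equation}

Let $B$ be the $n\times n$ matrix with entries $B_{ss'}=\sum_{i=1}^m(L_i)_{[s]}z_i^{[s']}$ for $0\le s,s'<n$. If $0<j<n$, then $\zeta\tau^j\pi^{-e}$ lies in $\DD^0$ for every $\zeta$. The maps $\zeta\mapsto\zeta^{q^s}$ are linearly independent, so \eqref{gen} shows that $B$ is diagonal. For $j=0$ we obtain $\sum_s\zeta^{q^s}B_{ss}=0$ whenever $\zeta$ has trace zero over $\F_q$. By Moore's criterion, the corresponding vectors $(\zeta^{q^s})_s$ span the hyperplane of vectors with sum zero. Hence $B$ is scalar. Its rank is at most $m<n$, and therefore $B=0$.

It remains to show that the $m\times n$ matrix $(z_i^{[s]})$ has rank $m$. Apply \eqref{gen} with $L=\tau^\nu\iota_a$, $\zeta=1$ and $j=0$. By \eqref{zi} we get
$$\sum_{e\ge1}w_{i,e}^{q^\nu}T^e=\sum_{s=0}^{n-1}(\tau^\nu\iota_a)_{[s]}\,z_i^{[s]}\qquad(1\le i\le m,\ 0\le\nu<m).$$
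The determinant of the left-hand sides has leading term $\det(w_{i,1}^{q^\nu})T^m\neq0$. So the rank is $m$, and $B=0$ forces $(L_i)_{[s]}=0$ for all $i$ and $s$.
\end{proof}

\begin{prop}\label{norel}
No non-zero element of $\kappa[[Y_1,\dots,Y_m]]$ vanishes on $\Y$.
\end{prop}
\begin{proof}
Let $\mathfrak a\subset\kappa[[Y]]$ be the ideal of the series which vanish on $\Y$. It is radical and stable under the substitutions $Y\mapsto\zeta Y$ with $\zeta\in\F_q$. We claim that $W={\rm Spf}\,\kappa[[Y]]/\mathfrak a$ is a formal subgroup of $\widehat{\mathbb G}_a^m$.

Let $P\in\mathfrak a$ and $y,y'\in\Y$. The series $G(Y')=P(y+Y')\in\cO_C[[Y']]$ vanishes at $y'^Q$ for every power $Q$ of $q^h$. So its part $G^{<J}$ of degree less than $J$ satisfies $|G^{<J}(y'^Q)|\le|y'|^{JQ}$. Let $\mu:C\to\kappa$ be a $\kappa$-linear map, applied to power series coefficientwise. By Lemma \ref{frob} we have $|\mu(G^{<J})(y')|\le|y'|^J$. Letting $J\to\infty$ and varying $y'$, we see that $\mu(G)\in\mathfrak a$.

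Now let $\lambda$ be a continuous linear form on $\kappa[[Y']]/\mathfrak a$, and put $P_\lambda=(1\otimes\lambda)P(Y+Y')\in\kappa[[Y]]$. Since $\lambda$ kills all monomials of large degree, $\mu(P_\lambda(y))=\lambda(\mu(G))=0$. This holds for all $\mu$ and $y$, so $P_\lambda\in\mathfrak a$. As $\lambda$ is arbitrary, $P(Y+Y')$ vanishes on $W\times W$. This proves the claim.

A reduced connected formal group of finite type over a perfect field is formally smooth, by the structure theorem of Dieudonn\'e and Cartier \cite[Chapter II]{De}. Suppose that $\mathfrak a\neq0$, so that $s=\dim W<m$. After reordering, $Y_1,\dots,Y_s$ are coordinates on $W$. Then $\mathfrak a$ contains a series $Y_m-\phi(Y_1,\dots,Y_s)$, and $\phi$ is additive because $W$ is a subgroup. This series is a sum of monomials $cY_i^{p^j}$. The automorphisms of $\F_q$ are linearly independent, so the substitutions $Y\mapsto\zeta Y$ show that its $\F_q$-linear part also lies in $\mathfrak a$.

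We have thus found $\lambda_1,\dots,\lambda_m\in\kappa\tw$ with $\lambda_m=1$ and
$$\sum_i\lambda_i\ell(dz_i)=0\qquad(d\in\DD^0\cap\cO_\DD).$$
The $\lambda_i$ commute with $\tau^h$. By \eqref{ell}, the identity therefore holds for all $d\in\DD^0$. Proposition \ref{linear} gives $\ell=\lambda_m\ell=0$, contrary to Lemma \ref{alpha}.
\end{proof}

\subsection{Displacements in Serre--Tate coordinates}
Let $d\in\DD^0\cap\cO_\DD$. The reduced norm of $1+\pi^Nd$ is congruent to $1$ modulo $\pi^{2N}$. The norm maps $1+\pi^{2N}\F_{q^n}[[\pi]]$ onto $1+\pi^{2N}\F_q[[\pi]]$. So for all large $N$ we can choose
$$g_N=1+\pi^Nd+\pi^{2N}d_N\in K,\qquad d_N\in\cO_\DD .$$

\begin{prop}\label{disp}
Let $e\ge1$ and $J=q^{he}$. There is a system $Y=(Y_1,\dots,Y_m)$ of analytic coordinates on a neighbourhood of $a$ in $S$, with $Y(a)=0$ and the following property. Let $d$ and $g_N$ be as above, and assume that $y=y(d)\ne0$. Then
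$$|Y(g_Na)-y^Q|=O(|y|^{JQ})\qquad(Q=q^{hN},\ N\to\infty).$$
\end{prop}
\begin{proof}
For $b\in S$ write $\Phi_b^e=\Psi_b\tau^{he}$. Then $\Psi_b$ is an additive polynomial whose linear coefficient is a power of $b_h$. Thus $w_{i,e}^J$ is a simple root of $\Psi_a$. By the implicit function theorem, for $b$ near $a$ there is a unique root $W_i(b)$ of $\Psi_b$ near $w_{i,e}^J$, and it is analytic in $b$. Put
$$Y_i(b)=\alpha\bigl(\Psi_a(W_i(b))\bigr).$$

We differentiate the identity $\Psi_b(W_i(b))=0$ at $b=a$. It shows that the differential of $b\mapsto\Psi_a(W_i(b))$ is the negative of that of $b\mapsto\Psi_b(w_{i,e}^J)=\Phi_b(\Phi_b^{e-1}(w_{i,e}))$. The polynomial $\Phi_b$ has derivative zero, so only the coefficients of the outer $\Phi_b$ contribute. We obtain
$${\rm d}Y_i=-\alpha_0\sum_{j=h}^{n-1}w_{i,1}^{q^j}\,{\rm d}b_j\qquad\text{at }b=a.$$
This matrix is invertible by Moore's criterion. Hence $Y$ is a system of coordinates, and there is a constant $c$ with $|b-a|\le c|Y(b)|$ for $b$ near $a$.

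Now take $b=g_Na$ and put $w'=\iota_b(\pi^{-e}g_Nz_i)$. By Lemma \ref{iota}-(3) we have $w'=\theta_{g_N}(w_{i,e})$, so $\Phi_b^e(w')=0$. By Lemma \ref{iota}-(2),
\begin{equation}\label{near}
|w'-\iota_a(\pi^{-e}g_Nz_i)|\le|b-a|.
\end{equation}
Further,
$$\iota_a(\pi^{-e}g_Nz_i)=w_{i,e}+\Phi_a^{N-e}\bigl(\iota_a((d+\pi^Nd_N)z_i)\bigr),$$
which tends to $w_{i,e}$ by \eqref{contract} and \eqref{zi}. Since $b\to a$, it follows that $W_i(b)=w'^J$ for large $N$. Thus $Y_i(b)=\alpha(\Phi_a^e(w'))$.

Applying $\alpha\Phi_a^e$ to \eqref{near} and using \eqref{contract}, we get $|Y_i(b)-\ell(g_Nz_i)|\le|b-a|^J$. Since $\ell(z_i)=0$, formula \eqref{ell} gives $\ell(g_Nz_i)=y_i^Q+\ell(d_Nz_i)^{Q^2}$. Therefore
$$|Y(b)-y^Q|\le\max\{|a|^{Q^2},\ c^J|Y(b)|^J\}.$$
We have $J\ge2$ and $Y(b)\to0$, and $|a|^{Q^2}\le|y|^{JQ}$ for large $N$. So this inequality first yields $|Y(b)|\le|y|^Q$ for large $N$, and then the claim.
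\end{proof}

\subsection{Proof of Theorem \ref{local}}
Suppose that a non-zero $f\in\cO_C[[u_h,\dots,u_{n-1}]]$ vanishes on $Ka$. Let $\nu<\infty$ be its order of vanishing at $a$. Take $e$ with $J=q^{he}>\nu$, and write $f=G_e(Y)$ near $a$ in the coordinates of Proposition \ref{disp}. Then $G_e$ is a convergent power series of order $\nu$.

Let $y\in\Y$ be non-zero, with $g_N$ as before. We have $G_e(Y(g_Na))=0$. Near the origin, $G_e$ is Lipschitz and $G_e-G_e^{<J}=O(|Y|^J)$. Hence Proposition \ref{disp} gives
$$|G_e^{<J}(y^Q)|=O(|y|^{JQ}).$$
Choose a $\kappa$-linear map $\mu:C\to\kappa$ which is non-zero on some coefficient of $G_e$ of degree $\nu$, and put $P_e=\mu(G_e^{<J})\in\kappa[Y]$. This polynomial has order $\nu$. By Lemma \ref{frob} it satisfies $|P_e(y)|\le|y|^J$ for all $y\in\Y$.

The ring $\kappa[[Y]]$ is compact, so as $e\to\infty$ a subsequence of the $P_e$ converges. The limit has order $\nu$ and vanishes on $\Y$. This contradicts Proposition \ref{norel} and proves the first assertion of the theorem. The second is the case of one factor in the next corollary. \qed

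\begin{cor}\label{primes}
Let $R$ be the ring \eqref{ST}, and for each $o$ let $K_o$ be open in the norm one group of $\End^0(\G_{o,x})$. A prime ideal $\q\subset R$ which is stable under $\prod_oK_o$ has the form $(u_{o,i}:i<h_o)$ for some $h=(h_o)$.
\end{cor}
\begin{proof}
Let $h_o\le r$ be maximal such that $u_{o,i}\in\q$ for all $i<h_o$. We may assume that some $h_o$ is less than $r$. The element $u=\prod_{h_o<r}u_{o,h_o}$ does not lie in $\q$. Complete it to a system of parameters of $R/\q$. A minimal prime over the other parameters defines a one-dimensional quotient in which $u\ne0$, and its normalization is $k[[t]]$.

We obtain a $C$-point $(a_o)_o$ at which $\q$ vanishes, where $a_o$ has height exactly $h_o$. Every $f\in\q$ then vanishes on $\prod_oK_oa_o$. We apply the first assertion of Theorem \ref{local} to one factor with $h_o<r$ at a time, keeping the other coordinates fixed. It shows that $f$ vanishes on the whole locus where $u_{o,i}=0$ for all $o$ and $i<h_o$.
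\end{proof}

\section{Hasse invariants and closed stable sets}
We return to the global notation of Section \ref{sec:var}. Over a reduced base on which the height at $o$ is at least $h_o$, a uniformizer at $o$ acts on the formal group of $\G_o$ by a series $Hz^{q_o^{h_o}}+\cdots$, where $q_o=q^{\deg o}$. The coefficient $H$ is a section of $\omega_o^{q_o^{h_o}-1}$, called the Hasse invariant. It vanishes exactly where the height exceeds $h_o$.

\subsection{The proper case}
\begin{prop}\label{nocurve}
In cases {\rm (b)} and {\rm (c)}, let $S$ be a smooth projective connected curve over $k$. A morphism $S\to M$ along which the height is constant is itself constant.
\end{prop}
\begin{proof}
Let $\E\to\E'\leftarrow{}^\tau\E$ be the diagram over $X\times S$. In case (b) we take $\E=\E_i$ and $\E'=\E_{i+1}$, for each of $r$ consecutive indices $i$.

Both cokernels have degree zero on $S$. At $o\in\Sigma$ this holds because the Hasse invariant trivializes a positive power of $\omega_o$. At $\infty$ in case (b), the bundles $V_i=\E_{i+1}/\E_i$ satisfy $V_{i+1}\simeq{\rm Frob}_q^*V_i$ and $V_{i+r}\simeq V_i$, so again the degree is zero.

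Twist the diagram by a sufficiently ample line bundle on $X$. We may then assume that on each fibre over $S$ the sheaves $\E$ and $\E'$ are globally generated and have no $H^1$. Their direct images $P$ and $P'$ on $S$ are vector bundles whose formation commutes with base change. The two injections give
$$\deg P=\deg P'=\deg{\rm Frob}_q^*P=q\deg P.$$
Hence $\deg P=\deg P'=0$.

Let $Y\subset X$ be a finite subscheme disjoint from $\Sigma\cup\{\infty\}$. On $Y\times S$ the three sheaves in the diagram are isomorphic. Thus the direct image $V$ of $\E|_{Y\times S}$ satisfies ${\rm Frob}_q^*V\simeq V$. By Lang's theorem it becomes trivial on a finite \'etale cover of $S$, and we replace $S$ by a connected such cover. If $Y$ is large enough, the restriction maps $P\to V$ and $P'\to V$ are injective on every fibre. A subbundle of degree zero in a trivial bundle on $S$ is trivial, since the associated map to a Grassmannian is constant. So $P$ and $P'$ are trivial.

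The surjection $\cO_X\boxtimes P\to\E$ now defines a morphism from $X_k\times S$ to a Grassmannian. For $y\in Y(k)$ the degrees of $\E|_{y\times S}$ are non-negative. Counted with the multiplicities of $Y$ they add up to $\deg V=0$, so they vanish. The morphism therefore contracts $y\times S$, and by the rigidity lemma it factors through $X_k$. Hence $\E$ is pulled back from $X_k$, and so is $\E'$.

Since $S$ is proper and connected, all homomorphisms between such pull-backs are constant along $S$. This applies to the $\cD$-action, the injections and the level structure.
\end{proof}

\begin{cor}\label{reach}
In cases {\rm (b)} and {\rm (c)}, every non-empty closed stable set $Z$ contains a point whose $v$-Hecke orbit is finite.
\end{cor}
\begin{proof}
Let $h$ be maximal among the heights which occur on $Z$. The set $Z\cap M^{\ge h}$ is non-empty, stable and proper, and the height is constant on it. By Proposition \ref{nocurve} it contains no curve, so it is finite.
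\end{proof}

\subsection{Drinfeld modular varieties}
In this subsection we are in case (a), and $\tau$ is the $q$-th power map. For non-zero $c\in A$ put $\deg c=\dim_{\F_q}A/cA$. Consider the $\F_q$-algebra homomorphisms $\varphi:A\to R\{\tau\}$, for $k$-algebras $R$, with the prescribed constant terms and with $\deg_\tau\varphi_c\le r\deg c$. They are represented by a finitely generated $k$-algebra. We grade it by giving the coefficients of $\tau^i$ the weight $q^i-1$, and we let $N_r$ be its Proj.

The geometric points of $N_r$ are the isomorphism classes of Drinfeld modules of characteristic $o$ and rank at most $r$. The closed subset $N_{r-1}$ is the zero locus of one leading coefficient. The forgetful map $M\to N_r\setminus N_{r-1}$ is finite and surjective. For a closed subset $Z\subset M$, let $\overline Z$ be the closure of its image in $N_r$. Let $\varpi\in A$ generate a positive power of the prime ideal $v$. Hecke translation at $v$ amounts to dividing by finite submodules killed by a power of $\varpi$.

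\begin{lem}\label{boundary}
Let $Z\subset M$ be closed and stable. If $\overline\varphi\in\overline Z(k)$ and $\overline H$ is a submodule of $\overline\varphi[\varpi^N]$, then $\overline\varphi/\overline H\in\overline Z(k)$.
\end{lem}
\begin{proof}
Choose a Drinfeld module $\varphi$ coming from $Z(C)$ which has coefficients in $\cO_C$ and reduces to $\overline\varphi$. The linear coefficient of $\varphi_{\varpi^N}$ is a unit. By Hensel's lemma, reduction is an isomorphism of $A$-modules from $\varphi[\varpi^N]\cap\cO_C$ onto $\overline\varphi[\varpi^N]$. Let $H$ be the lift of $\overline H$, and put $f(z)=\prod_{w\in H}(z-w)$.

The quotient $\varphi'=\varphi/H$ is defined by $\varphi'_cf=f\varphi_c$. It comes from $Z(C)$. As $f$ is monic, $\varphi'$ has coefficients in $\cO_C$, and its reduction is $\overline\varphi/\overline H$.
\end{proof}

\begin{prop}\label{drinfeld}
Theorem \ref{main}-{\rm (1)} holds in case {\rm (a)}.
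\end{prop}
\begin{proof}
We use induction on $r$. Let $Z_0$ be a component of $Z$, of dimension $\delta$ and generic height $h$. We must show that $\delta\ge r-h$, and we may assume that $h<r$. By Lemma \ref{comp} we may also assume that all components of $Z$ have dimension $\delta$. Proposition \ref{finite} gives $\delta\ge1$.

Choose a closed irreducible curve in $Z_0$ of generic height $h$. It is affine, so it has a place at infinity. This place gives a point $\varphi\in Z(C)$ of height $h$, defined over a complete discretely valued field, which has stable reduction of some rank $r'<r$.

We apply Tate uniformization \cite[\S7]{Dr}, enlarging the field if necessary. There are a Drinfeld module $\psi$ of rank $r'$ with good reduction and a projective $A$-submodule $\Lambda\subset\psi(C)$ of rank $r-r'$, meeting every ball in a finite set, such that
$$e_\Lambda\psi_c=\varphi_ce_\Lambda,\qquad e_\Lambda(z)=z\prod_{0\ne\lambda\in\Lambda}(1-z/\lambda).$$
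The same formula attaches to each submodule $\Lambda'\subset\Lambda$ a Drinfeld module $\varphi_{\Lambda'}$ of rank $r'+{\rm rank}\,\Lambda'$. It has height $h$, because its formal module is isomorphic to that of $\psi$.

Write $\Lambda=\Lambda'\oplus\Lambda''$ with $\Lambda''$ of rank one, and put $\Lambda_N=\Lambda'\oplus\varpi^N\Lambda''$. There is an isogeny $\varphi_{\Lambda_N}\to\varphi$ with kernel $\Lambda/\Lambda_N$, so $\varphi_{\Lambda_N}$ comes from $Z(C)$. The $\Lambda_N$ decrease to $\Lambda'$. Hence $e_{\Lambda_N}\to e_{\Lambda'}$ and $\varphi_{\Lambda_N}\to\varphi_{\Lambda'}$ coefficientwise. It follows that $\varphi_{\Lambda'}$ satisfies the homogeneous equations of $\overline Z$.

Thus $\overline Z$ has a $C$-point, and therefore a $k$-point, of rank $r-1$ and height $h$. By Lemma \ref{boundary}, the inverse image of $\overline Z$ in the Drinfeld modular variety of rank $r-1$ is closed and stable. By induction its dimension is at least $r-1-h$. On the other hand $\dim(\overline Z\cap N_{r-1})\le\delta-1$. Hence $\delta\ge r-h$.
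\end{proof}

\begin{lem}\label{sspoint}
In case {\rm (a)}, every connected component $Y$ of $M^{\ge h}$ contains a supersingular point.
\end{lem}
\begin{proof}
Assume that $h<r$. Let $c\in A$ have valuation one at $o$. On the projective variety $\overline Y$, the coefficient of $\tau^{h\deg o}$ in $\varphi_c$ extends the Hasse invariant. Its zero locus is the set of points of height greater than $h$. This locus is non-empty and has dimension at least $r-h-1$.

The points of $N_{r-1}$ of height greater than $h$ form a set of dimension at most $r-h-2$, which is empty if $h=r-1$. So $Y$ meets $M^{\ge h+1}$, and then it contains a connected component of $M^{\ge h+1}$. We conclude by descending induction on $h$.
\end{proof}

\section{Proof of the main theorem}
We now prove Theorem \ref{main}. If $r=1$, then $M$ is finite and all its points are supersingular, so we assume that $r\ge2$.

(1) By Proposition \ref{drinfeld}, only cases (b) and (c) remain. Let $Z_0$ be an irreducible component of $Z$. The union of the orbits which meet $Z_0$ is closed by Lemma \ref{comp}. By Corollary \ref{reach} it contains a finite orbit, and hence $Z_0$ contains a point $x$ with finite orbit. By Proposition \ref{finite}, $x$ is supersingular and the ideal of $Z$ in $\widehat\cO_{M,x}$ is stable under a group $\prod_oK_o$.

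Let $\q$ be a minimal prime over the ideal of $Z_0$ in $\widehat\cO_{M,x}$. By flatness, $\q$ contracts to the ideal of $Z_0$ in $\cO_{M,x}$, and it is one of the finitely many minimal primes over the ideal of $Z$. After shrinking the $K_o$ we may therefore assume that they preserve $\q$. By Corollary \ref{primes}, $\q$ is the ideal of some $M^{\ge h}$. So $Z_0$ and $M^{\ge h}$ agree near $x$. As $M^{\ge h}$ is smooth, $Z_0$ is one of its connected components.

(2) The closure of the orbit is stable by Lemma \ref{comp}, and it is contained in $M^{\ge h}$. Each of its irreducible components contains a point of the orbit, and so has generic height $h$. Now apply (1).

(3) By (2) it is enough to show that the prime-to-$o$ orbit of $x$ meets every connected component $Y$ of $M^{\ge h}$. At every level, each component of the closed stratum contains a supersingular point. This is Lemma \ref{sspoint} in case (a). In case (b) it follows from the proof of (1) applied to $Z=M^{\ge h}$, with a place $v$ prime to that level.

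Lift $x$ to a point $\widetilde x$ in the tower of the strata $M^{\ge h}$ of all levels prime to $o$ and $\infty$. The supersingular sets are finite at each level. So there is a supersingular point $\widetilde y$ of the tower which lies on the same component as $\widetilde x$ at every level. The supersingular points form one Hecke orbit, so some $g\in(D\otimes\A^{\infty,o})^\times$ moves $\widetilde y$ to a point above $Y$. Then $\widetilde xg$ also lies above $Y$. \qed

\appendix
\section{A lemma on Frobenius powers}
Let $\kappa\subset C$ be a finite field with $Q_0$ elements. For a $\kappa$-linear map $\mu:C\to\kappa$ and $G\in C[Y_1,\dots,Y_m]$, let $\mu(G)\in\kappa[Y_1,\dots,Y_m]$ be obtained by applying $\mu$ to the coefficients. We do not require $\mu$ to be continuous.

\begin{lem}\label{frob}
Let $y\in C^m$ and $\rho\ge0$. Suppose that $|G(y^Q)|=O(\rho^Q)$ as $Q\to\infty$ through the powers of $Q_0$. Then $|\mu(G)(y)|\le\rho$.
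\end{lem}
\begin{proof}
Write $G=\sum_{i=1}^s\gamma_iP_i$, where $P_i\in\kappa[Y]$ and $\gamma_1,\dots,\gamma_s\in C$ are linearly independent over $\kappa$. Then $G(y^Q)=\sum_i\gamma_iP_i(y)^Q$. Apply the hypothesis with $QQ_0^j$ in place of $Q$ and take the $Q_0^j$-th root. This gives
$$\Bigl|\sum_{i=1}^s\gamma_i^{Q_0^{-j}}P_i(y)^Q\Bigr|=O(\rho^Q)\qquad(0\le j<s).$$
The matrix $(\gamma_i^{Q_0^{-j}})$ is invertible by Moore's criterion over $\kappa$, and it does not depend on $Q$. Hence $|P_i(y)|^Q=O(\rho^Q)$, that is, $|P_i(y)|\le\rho$ for every $i$. Since $\mu(G)=\sum_i\mu(\gamma_i)P_i$, the lemma follows.
\end{proof}

\end{document}
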